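\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\Bg}{\mathfrak{B}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Energy growth and Morse index]{Linear energy growth and the Morse index of solutions to the Allen-Cahn equation in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, with no stability assumption, that a solution of the Allen-Cahn equation in $\R^2$ with linear energy growth has finitely many ends, all of multiplicity one. Its Morse index is finite, and is bounded in terms of the energy density alone. For the quartic potential we also show that the index of a solution with $2k$ ends can be smaller than $k(k-1)/2$.
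\end{abstract}

\maketitle

\section{Introduction}

We study solutions $u:\R^2\to(-1,1)$ of
\begin{equation}\label{AC}
\Delta u=W'(u).
\end{equation}
The potential $W\in C^\infty([-1,1])$ is positive in $(-1,1)$ and satisfies $W(\pm1)=W'(\pm1)=0<W''(\pm1)$. Its only critical point in $(-1,1)$ is $0$, and $W''(0)<0$. Let $g$ be the heteroclinic profile, given by $g'=\sqrt{2W(g)}$ and $g(0)=0$, and put $\sigma_0=\int_\R g'^2$. The Morse index $\ind(u)$ is the supremum of the dimensions of subspaces of $C_0^\infty(\R^2)$ on which
\[Q(\psi):=\int_{\R^2}|\nabla\psi|^2+W''(u)\psi^2\]
is negative definite.

When the energy in $B_R$ is $O(R)$, each blowing down limit of $u$ is a finite union of rays with integer multiplicities \cite{HT}. Wang \cite{Wang} showed that this limit is unique. Assuming in addition that $\ind(u)<\infty$, he showed that the multiplicities are one and that $u$ converges exponentially to $g$ along each ray. Wang and Wei \cite{WW} later removed the energy bound from this statement, by deducing it from the finiteness of the index. Our first result removes the other hypothesis.

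\begin{thm}\label{main1}
Assume only that
\begin{equation}\label{growth}
\liminf_{R\to\infty}\frac1R\int_{B_R}W(u)<\infty.
\end{equation}
Then there are $k\geq1$, distinct unit vectors $e_1,\dots,e_{2k}$ with $\sum e_i=0$, and constants $t_i$ and $c,C>0$, such that, with alternating signs,
\begin{equation}\label{ends}
\big|u(X)-g\big(\pm(X\cdot e_i^\perp-t_i)\big)\big|\leq Ce^{-c|X|}
\end{equation}
whenever $e_i$ is the vector of the list closest to $X/|X|$. In particular every ray of the blowing down limit has multiplicity one, and the energy in $B_R$ is $(2k\sigma_0+o(1))R$. Moreover $\ind(u)<\infty$.
\end{thm}

A solution satisfying \eqref{ends} is said to have $2k$ ends; see \cite{DKP}. Such solutions were known to have finite index \cite{KLP}, but with a bound depending on the solution. Our second result gives a uniform bound, together with a quantitative form of the theorem of Wang and Wei.

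\begin{thm}\label{main2}
\begin{itemize}
\item[(i)] There is $c=c(W)>0$ such that every solution of \eqref{AC} satisfies
\[\ind(u)\geq c\int_{\R^2}\big(4W(u)^2-|\nabla u|^4\big).\]
\item[(ii)] For every $k$ there is $C(k,W)$ such that every solution with $2k$ ends satisfies $\ind(u)\leq C(k,W)$.
\end{itemize}
\end{thm}

The integrand in (i) is nonnegative by Modica's inequality \cite{Modica}. We will see that for a solution with $2k$ ends the integral is the area of the convex polygon with sides $2\sigma_0e_i^\perp$.

\begin{coro}\label{equiv}
The following are equivalent: $u$ satisfies \eqref{growth}; $\int(4W(u)^2-|\nabla u|^4)<\infty$; $u$ has finitely many ends; $u$ has finite Morse index.
\end{coro}

Mantoulidis \cite{Man} proved that $\ind(u)\geq k-1$. Thus a family of solutions has bounded index if and only if it has bounded energy density.

For the elliptic sine-Gordon equation, which is integrable, Liu and Wei \cite{LW} proved that $\ind(u)=k(k-1)/2$. They listed the value of the index for other potentials as an open question. Our last result shows that their formula fails for $W(u)=(1-u^2)^2/4$. For this potential let $u_k$ be the saddle solution of \cite{ACM}. It is positive in a sector of opening $\pi/k$ and odd across the $k$ lines generated by the sides of this sector.

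\begin{thm}\label{main3}
Let $W(u)=(1-u^2)^2/4$. Then $u_k$ has $2k$ ends and
\[0<\liminf_{k\to\infty}\frac{\ind(u_k)}{k^2}\leq\limsup_{k\to\infty}\frac{\ind(u_k)}{k^2}\leq0.491.\]
In particular $\ind(u_k)<k(k-1)/2$ for all large $k$.
\end{thm}

The solutions of \cite{KLPW} are glued from $k(k-1)/2$ distant four-ended solutions, each of which is unstable, so their index is at least $k(k-1)/2$. Hence the number of ends does not determine the index. Theorem \ref{main3} also shows that $C(k,W)$ cannot in general grow more slowly than $k^2$. We do not know whether $\ind(u)\leq Ck^2$ always holds; our constant is not explicit.

The main tool is the convex potential of the stress tensor, which comes from Smyrnelis \cite{Smy} and was used in \cite{Wang} to prove uniqueness of the blowing down limit. We observe that it is monotone and bounded below along each end, which forces multiplicity one, and that the index controls its Monge-Amp\`ere mass. We also use the phase $g^{-1}(u)$ and its defect. For the quartic potential, the Harnack inequality in Lemma \ref{harnack} and the identity \eqref{ground} appear in Long and Zou \cite{LZ}, who attribute their framework to work of OpenAI. The proof of Theorem \ref{main2}(ii) views almost parallel interfaces as repelling particles, as in the Toda reduction of \cite{WW}. Its induction is modelled on the proof that finitely many repelling particles collide only finitely often \cite{Vas}.

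Points are written $X=(x,y)$, and $A\asymp B$ means $cB\leq A\leq CB$. Section 2 contains preliminaries, and Section 3 proves \eqref{ends}. Section 4 proves Theorem \ref{main2}(i) and completes the proof of Theorem \ref{main1}. Theorems \ref{main2}(ii) and \ref{main3} are proved in Sections 5 and 6.

\section{The defect and the convex potential}

Put
\[z=g^{-1}(u),\quad q=1-|\nabla z|^2,\quad \omega=2W(u)=g'(z)^2,\quad h=\omega q=2W(u)-|\nabla u|^2,\]
and $w=1-|u|$. Modica's inequality says that $0\leq q\leq1$. The letter $m$ stands for $\sqrt{W''(1)}$ where $u>0$ and for $\sqrt{W''(-1)}$ where $u<0$. Thus $w\asymp\sqrt\omega\asymp e^{-m|z|}$ and $|\nabla u|\leq Cw$.

The function $a=g''/g'$ is bounded, tends to $\mp m$ at $\pm\infty$, and satisfies $|a'|\leq Cg'$. Functions of one variable such as $a$ are evaluated at $z$. Equation \eqref{AC} and Bochner's formula give
\begin{equation}\label{bochner}
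\Delta z=aq,\qquad -\tfrac12\dv(\omega\nabla q)=\omega|\nabla^2z|^2+a'\omega q(1-q).
\end{equation}
Since $(-\Delta+W''(u))g'(z)=a'qg'(z)$, we also have
\begin{equation}\label{ground}
Q(g'(z)\varphi)=\int\omega|\nabla\varphi|^2+a'\omega q\varphi^2.
\end{equation}

Let $S_M=\{|z|\leq M\}$. Fix $M_0$ such that $W''(u)\geq c>0$ outside $S_{M_0}$. The usual barrier gives
\begin{equation}\label{decay}
w(X)\leq Ce^{-c\dist(X,S_{M_0})}.
\end{equation}

\begin{lem}\label{harnack}
We have $|\nabla q|+|\nabla^2z|\leq Cq$, with $C=C(W)$. Hence either $q>0$ everywhere, or $q\equiv0$ and $u=g(e\cdot X-t)$ for a unit vector $e$.
\end{lem}
\begin{proof}
Since $|\nabla z|\leq1$, interior estimates for $\Delta z=aq$ bound $\nabla^2z$ uniformly. Where $q\leq1/2$, the symmetric $2\times2$ matrix $\nabla^2z$ is controlled by its trace $aq$ and by $\nabla^2z\,\nabla z=-\nabla q/2$. So $|\nabla^2z|\leq C(q+|\nabla q|)$ everywhere, and \eqref{bochner} gives $|\Delta q|\leq C(q+|\nabla q|)$. The Harnack inequality and the gradient estimate now give $|\nabla q|\leq Cq$.
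\end{proof}

In particular the nodal set has curvature $O(q)$ where $q\leq1/2$. Moreover $z$ is almost affine on a large ball around any point where $q$ is small. Fix $M$, and let $\Gamma$ be a nodal arc on which $q$ is small. The flow of $\nabla z/|\nabla z|^2$ maps $\Gamma\times[-M,M]$ onto a subset of $S_M$, which we call the \emph{tube} of $\Gamma$. This map is bi-Lipschitz for the intrinsic distances, and $q$ changes by a bounded factor along each flow line.

By \eqref{AC}, the matrix below is a Hessian \cite{Smy,Wang}:
\begin{equation}\label{U}
\nabla^2U=hI+2\nabla u\otimes\nabla u.
\end{equation}
The function $U$ is convex and is determined up to an affine function. Let $P$ be the closure of $\nabla U(\R^2)$, and let $H_P(e)=\sup_{p\in P}p\cdot e$.

\begin{lem}\label{area}
The set $P$ is convex, and
\[|P|=\int\big(4W(u)^2-|\nabla u|^4\big)\asymp\int\omega^2q.\]
Condition \eqref{growth} holds if and only if $P$ is bounded, and if and only if $|P|<\infty$.
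\end{lem}
\begin{proof}
If $q\equiv0$, then $P$ is a segment of length $2\sigma_0$ and all is clear. Otherwise $\nabla^2U>0$, so $\nabla U$ is a diffeomorphism onto an open convex set. Its Jacobian is $4W^2-|\nabla u|^4=\omega^2q(2-q)$. An open convex set has finite area exactly when it is bounded.

Finally, normalize $\nabla U(0)=0$. Since $\Delta U=4W(u)$,
\[\frac4R\int_{B_R}W(u)=\int_{S^1}\nabla U(Re)\cdot e\,de\ \nearrow\ \int_{S^1}H_P.\]
If $P$ is unbounded, it contains a ray and the limit is infinite. Otherwise the limit is finite.
\end{proof}

\section{Multiplicity one without stability}

\begin{proof}[Proof of \eqref{ends}]
We may assume $q>0$. By Lemma \ref{area}, $P$ is a compact convex set with interior. Write $S=S_{M_0}$.

{\bf Step 1.} {\em $P$ is a polygon.}
Suppose $|X_j|\to\infty$ and $X_j/|X_j|\to e$. For fixed $Y$ and $Z$, divide the inequality
\[(\nabla U(X_j+Y)-\nabla U(Z))\cdot(X_j+Y-Z)\geq0\]
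by $|X_j|$. Letting $j\to\infty$ and then taking the supremum over $Z$, we get
\begin{equation}\label{face}
\nabla U(X_j+Y)\cdot e\to H_P(e).
\end{equation}
By \eqref{U}, any limit $\tilde u$ of $u(X_j+\cdot)$ therefore has $\tilde h=0$ and $\partial_e\tilde u=0$. So $\tilde u$ is either $\pm1$ or a heteroclinic with level lines parallel to $e$.

If $X_j\in S$, the second case occurs. The limit of $\nabla U(X_j+\cdot)$ then sweeps out a segment of length $2\sigma_0$ in the face of $P$ with outer normal $e$. Since $P$ has finite perimeter, only finitely many faces are this long. Call their outer normals $e_1,\dots,e_N$, in cyclic order.

In any closed subsector of the open sector between $e_i$ and $e_{i+1}$, \eqref{decay} shows that $\nabla^2U$ decays exponentially. Hence there is an affine function $\ell_i$, with gradient $p_i$, such that $U-\ell_i$ and its gradient decay exponentially there. Being a limit of tangent planes, $\ell_i$ satisfies
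\begin{equation}\label{below}
U\geq\ell_i\quad\text{in }\R^2.
\end{equation}
By \eqref{face}, $H_P(e)=p_i\cdot e$ in this sector. Thus $P$ is the polygon with vertices $p_i$, and $[p_{i-1},p_i]$ is its side with normal $e_i$.

{\bf Step 2.} {\em Every side has length $2\sigma_0$.}
Rotate, and subtract an affine function from $U$, so that $e_i=(1,0)$ and the corresponding side is $\{0\}\times[-b,b]$. Then $U_x\leq0$ in $\R^2$, while \eqref{below} gives $U\geq b|y|-C$. Hence $U(x,y)$ decreases, as $x\to+\infty$, to a convex function $\tilde U(y)\geq b|y|-C$. By \eqref{face}, $|\tilde U'|\leq b$. It follows that $\int_\R\tilde U''=2b$.

By Step 1, any limit $\tilde u$ of $u(\cdot+t,\cdot)$ as $t\to+\infty$ is constant or a heteroclinic in $y$, and it satisfies $\tilde U''=2\tilde u_y^2$. As $b>0$, it is a heteroclinic and $b=\sigma_0$. The function $\tilde U''$ leaves at most two choices for $\tilde u$, and the set of limits is connected. So $u(\cdot+t,\cdot)$ converges in $C^2_{loc}$ to a single profile $g_0(y)=g(\pm(y-t_i))$.

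Suppose now that $X_j=(x_j,y_j)\in S$ tends to infinity in the direction $e_i$, with $y_j\to+\infty$. Since $U_y$ increases in $y$ and $\tilde U'(+\infty)=b$, we get $U_y(X_j+Y)\to b$ for every $Y$. This contradicts Step 1. The case $y_j\to-\infty$ is the same. Thus, for a small $\lambda>0$, \eqref{decay} gives
\begin{equation}\label{strip}
w\leq Ce^{-c|y|}\quad\text{in }\{x\geq1,\ |y|\leq3\lambda x\}.
\end{equation}

{\bf Step 3.} {\em The convergence is exponential.}
Here we argue in the spirit of \cite{Gui}. Let $v=\chi(y/x)u_x$, where $\chi=1$ on $[-\lambda,\lambda]$ and $\chi$ is supported in $[-2\lambda,2\lambda]$. We have $U_{xy}=2u_xu_y$, and $U_x=O(e^{-cx})$ on $y=\pm\lambda x$. Therefore $\int vu_y\,dy=O(e^{-cx})$.

The operator $-\partial_y^2+W''(g_0)$ is nonnegative, and $0$ is a simple isolated eigenvalue with eigenfunction $g_0'$. By Step 2 and \eqref{strip}, on $|y|\leq2\lambda x$ we have $u\to g_0$ uniformly and $u_y\to g_0'$ in $L^2$. So for large $x$ the bounded function $F(x)=\int v^2dy$ satisfies
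\[\tfrac12F''\geq\int\big(v_y^2+W''(u)v^2\big)dy-Ce^{-cx}\geq cF-Ce^{-cx}.\]
Hence $F$ decays exponentially, and so does $u_x$ by interior estimates. Integrating in $x$ gives \eqref{ends} near the ray. Away from the rays it follows from \eqref{decay}.

The sign of $u$ changes across each ray, so $N=2k$ is even. The sides $2\sigma_0e_i^\perp$ of $P$ sum to zero.
\end{proof}

\section{Two estimates on the second variation}

\begin{lem}\label{upperQ}
There are constants $M',\delta',c,C$, depending only on $W$, such that for $K=S_{M'}\cap\{q\geq\delta'\}$ and all compactly supported Lipschitz $\varphi$,
\[Q(g'(z)\varphi)\leq C\int|\nabla\varphi|^2-c\int\omega^2q\varphi^2+C\int_K\varphi^2.\]
\end{lem}
\begin{proof}
Regard $\omega=g'^2$ as a function of $z$. Let $\alpha(z)=\int_{-\infty}^z\omega$ and $\kappa=1-\beta\alpha(\sigma_0-\alpha)/\omega$, with $\beta>0$ small. Then $|\kappa-1|+|\kappa'|\leq C\beta$. Using $\omega'=2a\omega$, one finds
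\[\tfrac12(\omega\kappa')'+a'\omega\kappa=a'\omega+\beta\omega^2.\]
Multiply the second equation in \eqref{bochner} by $\kappa\varphi^2$ and integrate by parts twice. This gives
\[\int(a'\omega+\beta\omega^2)q(1-q)\varphi^2=-\int\omega\Big(\kappa|\nabla^2z|^2+\frac{\kappa'a}2q^2\Big)\varphi^2+\int\omega\varphi\nabla\varphi\cdot(\kappa\nabla q-\kappa'q\nabla z).\]
We have $|\nabla q|\leq2|\nabla^2z|$ and $|\nabla^2z|^2\geq a^2q^2/2$. So \eqref{ground} and Young's inequality yield
\[Q(g'(z)\varphi)\leq C\int\omega|\nabla\varphi|^2-\beta\int\omega^2q\varphi^2+\int\Big(a'+C\beta-\frac{a^2}8\Big)\omega q^2\varphi^2.\]
For $\beta$ small and $M'$ large, the last integrand is nonpositive outside $S_{M'}$. On $S_{M'}\cap\{q<\delta'\}$ it is at most $\frac\beta2\omega^2q\varphi^2$, if $\delta'$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(i)]
We use two known results.
\begin{itemize}
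\item Every stable solution of \eqref{AC} in $\R^2$ has the form $g(e\cdot X-t)$; see \cite{GG} and \cite[Section 3]{WW}.
\item Let $\mu$ be a finite nonatomic measure on $\R^2$ and let $N\geq1$. There are $N$ annuli $\{r_j\leq|X-X_j|<R_j\}$, with $r_j\geq0$, each of measure at least $c\mu(\R^2)/N$, whose doubles $\{r_j/2\leq|X-X_j|<2R_j\}$ are disjoint. Here $c$ is absolute \cite[Theorem 1.1]{GNY}.
\end{itemize}
By the first result we may assume $1\leq I:=\ind(u)<\infty$. The same result and compactness give $R_0=R_0(W)$ such that $u$ is unstable in every ball of radius $R_0$ centered in $K$. At most $I$ such balls can be disjoint, so $|K|\leq CI$.

Apply the second result to $\mu=\omega^2q1_{B_R}dX$ with $N=2I+1$. Choose $0\leq\varphi_j\leq1$, equal to one on the $j$-th annulus and supported in its double, with $\int|\nabla\varphi_j|^2\leq C$. At least $I+1$ of these functions satisfy $Q(g'(z)\varphi_j)\geq0$. Summing Lemma \ref{upperQ} over them gives $\mu(\R^2)\leq C(I+1)+C|K|\leq CI$. Let $R\to\infty$ and use Lemma \ref{area}.
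\end{proof}

We turn to lower bounds on $Q$.

\begin{lem}\label{lowerQ}
There are $M\geq M_0$ and $C$, depending only on $W$, such that
\[Q(g'(z)\varphi)\geq\frac12\int\omega|\nabla\varphi|^2-C\int_{S_M}q\varphi^2.\]
\end{lem}
\begin{proof}
We claim that there are $M_1$ and $\delta$ such that
\[\sgn(z)\nabla z\cdot\nabla q\leq\tfrac{17}8mq\quad\text{where } |z|\geq M_1,\ 0<q\leq\delta.\]
Otherwise take solutions and points violating this, with $q\to0$ and, say, $z\to+\infty$. Translate the points to the origin and rotate. By Lemma \ref{harnack} and \eqref{bochner}, along a subsequence $z-z(0)\to y$, and $q/q(0)$ converges in $C^1_{loc}$ to a positive solution of $\Delta\tilde q=2m\tilde q_y$. Then $\psi=e^{-my}\tilde q$ is a positive entire solution of $\Delta\psi=m^2\psi$. Such a function is a positive superposition of the exponentials $e^{m\xi\cdot X}$ with $|\xi|=1$, so $|\nabla\psi|\leq m\psi$. Hence $\tilde q_y\leq2m\tilde q$, a contradiction.

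Let $\Theta=\min(q,\delta)\,\omega e^{-m|z|/2}$. We have $\dv(\omega\nabla z)=a\omega(2-q)$. Together with the claim, and after decreasing $\delta$ and increasing $M_1$, this gives
\[\sgn(z)\dv(\Theta\nabla z)\leq-\tfrac m4\Theta\quad\text{in }\{|z|\geq M_1\}.\]
Multiply by $\varphi^2$ times a cutoff in $z$ that vanishes for $|z|\leq M_1-1$, and integrate by parts. We obtain
\[\int\Theta\varphi^2\leq C\int\omega|\nabla\varphi|^2+C\int_{S_{M_1}}q\varphi^2.\]
Since $|a'|\omega q\leq Ce^{-m|z|/2}\Theta$, the lemma follows from \eqref{ground} by taking $M$ large.
\end{proof}

From now on $S=S_M$, and tubes refer to this $M$. For a nodal arc $\Gamma$ define
\[\Bg(\Gamma)=\inf\Big\{\#Z+\int_\Gamma q\dist_\Gamma(\cdot,Z)\,d\mathcal H^1:\ Z\subset\Gamma\text{ finite and nonempty}\Big\}.\]
This quantity is subadditive under subdivision of $\Gamma$.

\begin{prop}\label{reduction}
Let $u$ have $2k$ ends and let $\delta>0$ be small. Then $S$ is covered by at most $C(k,\delta)$ unit balls and the tubes of at most $C(k,\delta)$ nodal arcs $\Gamma_j$. These arcs have disjoint interiors, $q\leq2\delta$ on them, and $\int_{\Gamma_j}q\leq\delta$. Moreover
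\[\ind(u)\leq C(k,\delta)+C\sum_j\Bg(\Gamma_j).\]
\end{prop}
\begin{proof}
Since $P$ has perimeter $4k\sigma_0$, we have $\int\omega^2q\leq Ck^2$. By Lemma \ref{harnack}, the set $S\cap\{q\geq c\delta\}$ is covered by $C(k,\delta)$ unit balls centered in $S$. If $c$ is small, every other point of $S$ lies on the flow line through a nodal point where $q\leq\delta$.

Consider the components of $\{u=0,\ q<2\delta\}$ that contain such a nodal point. Integrating over their tubes shows that the total integral of $q$ along them is at most $Ck^2$. A component with an endpoint carries at least $c\delta$ of this integral, because $|\nabla q|\leq Cq$. A closed component carries at least $c$, because its total curvature is at least $2\pi$. There are at most $k$ other components. Subdividing all of them gives the arcs $\Gamma_j$.

On the tube $T_j$ of $\Gamma_j$, let $\bar\varphi$ be the average of $\varphi$ along flow lines. Then
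\[\int_{T_j}q\varphi^2\leq C\int_{\Gamma_j}q\bar\varphi^2+C\delta\int_{T_j}|\nabla\varphi|^2,\qquad \int_{\Gamma_j}\bar\varphi'^2\leq C\int_{T_j}|\nabla\varphi|^2.\]
On each ball, $C(k,\delta)$ linear conditions make $\int\varphi^2$ as small as we need relative to $\int|\nabla\varphi|^2$. Under these conditions Lemma \ref{lowerQ} gives
\[Q(g'(z)\varphi)\geq c\sum_j\int_{\Gamma_j}\big(\bar\varphi'^2-Cq\bar\varphi^2\big).\]
With Dirichlet conditions on $Z$, the diagonal of the Green function on $\Gamma_j$ is at most $\dist_{\Gamma_j}(\cdot,Z)$. By Bargmann's bound \cite[Section XIII.3]{RS}, the $j$-th form has index at most $C\Bg(\Gamma_j)$.
\end{proof}

By \eqref{ends}, $q$ decays exponentially along the nodal set, so every $\Bg(\Gamma_j)$ is finite. This completes the proof of Theorem \ref{main1}. Corollary \ref{equiv} follows from Theorem \ref{main1}, Theorem \ref{main2}(i) and Lemma \ref{area}.

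\section{The uniform bound on the Morse index}

Let $u$ have $2k$ ends. In this section constants may depend on $k$ and $W$, but not on $u$. In any coordinates,
\begin{equation}\label{vertical}
2\int_\R u_y^2\,dy\leq\int_\R U_{yy}\,dy\leq\operatorname{diam}P\leq2k\sigma_0.
\end{equation}
Hence a vertical line meets at most $n_0=n_0(k,W)$ nodal graphs that have slope at most $11$ and on which $q$ is small.

We will choose parameters in the order $\eta$, $R$, $\varepsilon$, $\delta$, with $R$ large and the others small. For a bounded interval $I$ write $\varrho=\varrho_I=\dist(\cdot,\partial I)$. A \emph{band} of order $n\leq n_0$ over $I$, with constant $A$, is a family of graphs
\[\gamma_-<f_1<\dots<f_n<\gamma_+\]
with slopes at most $\varepsilon$ in absolute value and with the following two properties. We call $\gamma_\pm$ the \emph{cuts}.
\begin{enumerate}
\item[(B1)] We have $f_{i+1}-f_i\geq2/\varepsilon$, $f_1-\gamma_-\geq1/\varepsilon$ and $\gamma_+-f_n\geq1/\varepsilon$, and $u$ vanishes on each $f_i$. Between the cuts, $|u-g(\pm(y-f_i(x)))|\leq\varepsilon$, where $f_i$ is the vertically nearest graph and the signs alternate. Also $\int_{\gamma_-}^{\gamma_+}w^2dy\leq A$ for each $x\in I$.
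\item[(B2)] For each cut $\gamma$ there are $\lambda\in(0,1/R]$ and a constant slope $t$ such that $|f_i'-t|+|\gamma'-t|\leq A\lambda$ for all $i$, and
\[w\leq A\lambda e^{-\lambda\varrho},\qquad|u_x+tu_y|\leq A\lambda^2e^{-\lambda\varrho}\qquad\text{where }|y-\gamma(x)|\leq2.\]
\end{enumerate}
Both properties pass to subintervals of $I$.

Fix $\theta$ with $|\tan\theta|\leq\varepsilon$, and put $\tau=(\cos\theta,\sin\theta)$ and $\nu=(-\sin\theta,\cos\theta)$. Define
\begin{gather*}
v_i=f_i'-\tan\theta,\qquad V_i=e^{-m(f_{i+1}-f_i)\cos\theta},\qquad\gamma_i=\tfrac12(f_i+f_{i+1}),\\
E(x)=\sum v_i^2+\sum V_i+\int_{\gamma_-}^{\gamma_+}u_\tau^2\,dy,\qquad H(x)=2n\sigma_0-\big[\nabla U\cdot\nu\big]_{y=\gamma_-}^{y=\gamma_+}.
\end{gather*}
Here $u_\tau=\tau\cdot\nabla u$. The function $H$ is a version of the Hamiltonian of \cite{Gui}. Let $E^*(x)$ be the supremum of $E(x')$ over $|x'-x|\leq R$. Let $w^*(x)$ be the supremum of $w(x',y)$ over $|x'-x|\leq R$ and $|y-\gamma_\pm(x')|\leq2$.

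\begin{lem}\label{slice}
Given $\eta>0$, there are $R$ and $C_\eta$ such that the following holds for all small $\varepsilon$. Let $\varrho(x)\geq R$ and put $\err=\eta\sqrt{E^*}+C_\eta w^*$. Then at $x$, with constants independent of $\eta$ and $A$:
\begin{itemize}
\item[(a)] $E\leq C(\sum v_i^2+\sum V_i+\err^2)$, and $|u_\tau|\leq C(\sqrt E+\err)$ between the cuts.
\item[(b)] $cE-C\err^2\leq H\leq CE+C\err^2$.
\item[(c)] The values of $U_x$ on any two of the graphs $\gamma_\pm,f_i,\gamma_i$ differ by a constant independent of $x$, plus $O(\sqrt E+\err)$. Moreover
\[\big[U_x\big]_{y=\gamma_-}^{y=\gamma_+}=-2n\sigma_0\sin\theta-2\sigma_0\sum v_i+O(\err).\]
\item[(d)] $\frac d{dx}U_x(x,\gamma_i(x))\geq cV_i-C\err^2$.
\end{itemize}
\end{lem}
\begin{proof}
All norms are taken on the vertical segment between the cuts.

{\bf Step 1.} Let $G_i=\partial_y\big[g(\pm(y-f_i(x)))\big]$. We claim that
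\begin{equation}\label{jacobi}
\Big\|u_\tau+\sum v_iG_i\Big\|_{L^2\cap L^\infty}+\|u_{\tau\tau}\|_{L^2}\leq\err.
\end{equation}
By interior estimates for $\Delta u_\tau=W''(u)u_\tau$, the left side and $\|\nabla u_\tau\|_{L^2}$ are at most $C(\sqrt{E^*}+w^*)$. Suppose that \eqref{jacobi} fails along a sequence with $\varepsilon\to0$ and $R,C_\eta\to\infty$. Then $w^*/\sqrt{E^*}\to0$. Put $\psi=u_\tau/\sqrt{E^*}$.

Centered at $(x,f_i(x))$, the functions $\psi$ subconverge to an entire solution of the equation linearized at $g(\pm y)$. Its $L^2$ norms on vertical lines are bounded. By the spectral gap it is a constant multiple of $g'(\pm y)$. The multiple is identified by the relation $u_\tau=-v_iu_y\cos\theta$ on $f_i$. So the left side of \eqref{jacobi}, restricted to any fixed distance $T$ from the graphs, is $o(\sqrt{E^*})$.

Beyond distance $T$ we have $W''(u)\geq c$. Test the equation with $\psi\chi^2e^{-c|x'-x|}$, where $\chi$ cuts off at distance $T$ from the graphs, at the cuts, and at $|x'-x|=R$. The three cutoff terms are $O(e^{-cT})+o(1)$, $o(1)$ and $o(1)$ respectively. By interior estimates, the rest of the left side of \eqref{jacobi} is $(O(e^{-cT})+o(1))\sqrt{E^*}$. This is a contradiction for large $T$.

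Estimate \eqref{jacobi} gives (a), and also $\sum v_i^2\leq C(\|u_\tau\|_{L^2}^2+\err^2)$.

{\bf Step 2.} Let $\Phi(t)=u(x,t/\cos\theta)$. Then $\Phi'=u_\nu+u_\tau\tan\theta$ and
\[\Phi''-W'(\Phi)=-u_{\tau\tau}+2u_{\tau\nu}\tan\theta+u_{\tau\tau}\tan^2\theta.\]
For $\varepsilon\ll\eta$ the right side is $O(\err)$ in $L^2$. Cut $\Phi$ off to $\pm1$ at the cuts and extend it to $\R$. This preserves the estimate.

As in \cite{CP}, let $\Phi_0$ be the piecewise solution of $\Phi_0''=W'(\Phi_0)$ with the same zeros and signs as $\Phi$. It consists of two halves of heteroclinics and $n-1$ long symmetric arches. The operator $-\partial_t^2+W''(g)$ is positive definite on each half line with the Dirichlet condition. By (B1), the equation for $\Phi-\Phi_0$ is therefore uniformly coercive on each nodal interval, and $\Phi-\Phi_0=O(\err)$ in $H^2$ there.

On an arch of length $d$, the constant $2W(\Phi_0)-\Phi_0'^2$ is positive and comparable to $e^{-md}$. It equals the derivative in $d$ of the integral of $\Phi_0'^2+2W(\Phi_0)$ over the arch. Since $\Phi_0$ is critical for variations vanishing at its zeros, we get
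\begin{equation}\label{energy1d}
2n\sigma_0-\int\big(\Phi'^2+2W(\Phi)\big)dt=\sum\Lambda_i+O(\err^2),\qquad\Lambda_i\asymp V_i.
\end{equation}
By \eqref{U},
\[\partial_y(\nabla U\cdot\nu)\,dy=(h+2\Phi'u_\nu)\,dt=\big(\Phi'^2+2W(\Phi)-u_\tau^2\sec^2\theta\big)dt.\]
Together with \eqref{energy1d} and Step 1, this proves (b).

For (c), write $U_{xy}=2u_xu_y=2u_\tau u_y\sec\theta-2u_y^2\tan\theta$. By \eqref{vertical}, the first term integrates to $O(\sqrt E)$ over any part of the segment. By \eqref{jacobi}, it integrates to $-2\sigma_0\sum v_i+O(\err)$ over the whole segment. Next, the integral of $\Phi'^2$ from a zero to an adjacent midpoint or cut equals the integral of $g'^2$ over the corresponding half line, up to $O(\sum\sqrt{V_i}+\err)$. Since $|\tan\theta|\leq\varepsilon\ll\eta$, (c) follows.

On $\gamma_i$ we have $\Phi_0'=0$ and $W(\Phi_0)\asymp V_i$, and \eqref{jacobi} gives $u_\tau=O(\err)$. So $\nabla u=O(\err)$ and $\omega\geq cV_i-C\err^2$ there. The derivative in (d) equals $h+2u_x(u_x+\gamma_i'u_y)\geq\omega-C|\nabla u|^2$, which proves (d).
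\end{proof}

\begin{prop}\label{band}
Fix $\eta$ small, then $R$ as in Lemma \ref{slice}, and then $\varepsilon$ small. In every band with constant $A$, the graph of each $f_i$ satisfies $\Bg\leq C(A)$.
\end{prop}
\begin{proof}
We use induction on $n$, and may assume $|I|>4R$. Let $x_0$ be the midpoint of $I$, and choose $\theta$ so that $\sum v_i(x_0)=0$. Let $\lambda_\pm$ be the parameters of the cuts. Put
\[s=\sqrt{\max(H(x_0),0)},\qquad b(x)=B\sum_{\lambda\in\{\lambda_+,\lambda_-,1/R\}}\lambda e^{-\lambda\varrho(x)},\]
with $B=B(A)$ large. Write $q_i(x)=q(x,f_i(x))$. Constants called $c$ or $C$ do not depend on $A$ or $\eta$.

{\bf Step 1.} {\em Conservation laws.}
By \eqref{U} and (B2), the derivatives of $\nabla U\cdot\nu$ and of $U_x$ along a cut are at most $C(A)\lambda^3e^{-2\lambda\varrho}$ and $C(A)\lambda^2e^{-2\lambda\varrho}$ respectively. So for large $B$,
\begin{equation}\label{conserve}
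|H(x)-H(x_0)|\leq b(x)^2,\qquad|U_x(x,\gamma_\pm(x))-U_x(x_0,\gamma_\pm(x_0))|\leq b(x).
\end{equation}
We can also arrange that $C_\eta w^*\leq b$, and that $E+s^2\leq b^2$ where $\varrho\leq2R$.

Where $\varrho\geq R$, Lemma \ref{slice}(b) gives $E\leq C(s^2+b^2)+C\eta^2E^*$. The function $b$ changes by a factor at most $e$ over a distance $R$. Taking the supremum of $E/(s^2+b^2)$ over $I$, we conclude that
\begin{equation}\label{Ebound}
E\leq C(s^2+b^2)\quad\text{on }I,\qquad\err\leq C(\eta s+b)\quad\text{on }\{\varrho\geq R\}.
\end{equation}
By \eqref{U}, $\frac d{dx}U_x(x,f_i(x))=2W(0)q_i$. Hence Lemma \ref{slice}(c) and \eqref{conserve} give
\begin{equation}\label{mass}
\int_{x_1}^{x_2}q_i\leq C\big(s+b(x_1)+b(x_2)\big)\quad\text{if }\varrho(x_1),\varrho(x_2)\geq R.
\end{equation}

Let $I_0=\{b\leq\eta s\}$, a possibly empty interval centered at $x_0$. On either of the two remaining end intervals, \eqref{mass} bounds the integral of $q_i$ over $\{\varrho\geq\varrho(x)\}$ by $Cb(x)/\eta$, provided $\varrho(x)\geq R$. Since $\int_Ib\leq6B$, Fubini's theorem gives $\int_{I\setminus I_0}q_i\varrho\leq C(A)$. It remains to treat $I_0$.

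{\bf Step 2.} {\em On long intervals some gap opens linearly.}
On $I_0$ we have $\err\leq C\eta s$. By Lemma \ref{slice}, \eqref{conserve} and \eqref{Ebound},
\begin{equation}\label{scale}
\sum v_i^2+\sum V_i\asymp s^2,\qquad\Big|\sum v_i\Big|\leq C\eta s\qquad\text{on }I_0.
\end{equation}
In particular $s\leq C\varepsilon$. For $n=1$, \eqref{scale} forces $I_0$ to be empty, which starts the induction.

By \eqref{mass}, $I_0$ splits into at most $C/\eta$ intervals $J$ with $\sum_i\int_Jq_i\leq\eta s$. Since $|f_i''|\leq Cq_i$, each $v_i$ oscillates by at most $C\eta s$ on $J$. Fix a small constant $c_1$, with $\eta\ll c_1$.

Suppose first that $|v_{i+1}-v_i|\leq c_1s$ on $J$ for all $i$. Then $\sum V_i\geq cs^2$ on $J$ by \eqref{scale}. By Lemma \ref{slice}(d), $\sum_iU_x(x,\gamma_i(x))$ increases at rate at least $cs^2$. By Lemma \ref{slice}(c) and \eqref{conserve}, it oscillates by at most $Cs$. Hence $|J|\leq C/s$, and $\int_Jq_i\varrho_J\leq C$ for all $i$. Such an interval makes a bounded contribution to $\Bg$.

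Otherwise there is an $i$ with $|v_{i+1}-v_i|\geq c_1s/2$ on all of $J$. Since $V_i\leq Cs^2$ at both ends of $J$, we obtain
\begin{equation}\label{open}
V_i\leq Cs^2e^{-cs\varrho_J}\quad\text{on }J.
\end{equation}

{\bf Step 3.} {\em In the second case $\gamma_i$ is a new cut.}
Fix a large constant $T$. In the region
\[\Omega=\{x\in J,\ f_i+T<y<f_{i+1}-T\},\]
$w$ is below a small constant $w_0$, and $\Delta w=m^2w+O(w^2)$.

On a parallelogram contained in $\Omega$, let $\zeta=2w_0\sum_\ell e^{-m\dist(\cdot,\ell)}$, where $\ell$ runs over the lines of the four sides. Then $\Delta\zeta=m^2\zeta$. For a suitable $C$, the function $\zeta-C\zeta^2$ is a supersolution that dominates $w$ on the boundary. Hence $w\leq\zeta$.

Put $d=f_{i+1}(x)-f_i(x)$. Take the parallelogram centered at $(x,\gamma_i(x))$ with two vertical sides at distance $\min(d,\varrho_J)$, and two sides parallel to $\tau$ at vertical distance $d/2-Csd-T$. It lies in $\Omega$ by \eqref{scale}. Using \eqref{open} and $s^{-Cs}\leq C$, we find that within distance $2$ of $\gamma_i$,
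\[w\leq CV_i^{(1-Cs)/2}+Ce^{-c\varrho_J}\leq Cse^{-cs\varrho_J}+Ce^{-c\varrho_J}.\]

Next, in $\Omega$ the functions $w-Cw^2$ and $e^{\pm cx}$ are positive supersolutions for $-\Delta+W''(u)$. On the top and bottom of $\Omega$ we have $w\geq c$, and $|u_\tau|\leq Cs$ by Lemma \ref{slice}(a). The maximum principle gives
\[|u_\tau|\leq Csw+Ce^{-c\varrho_J}\quad\text{in }\Omega.\]

Remove from $J$ the set $\{\varrho_J\leq1/s\}$, whose contribution to $\Bg$ is bounded by \eqref{mass}. On the rest, $e^{-c\varrho_J}\leq Cs^2e^{-cs\varrho_J/2}$. So $\gamma_i$ satisfies (B2) there, with $t=\tan\theta$, with $\lambda$ a small fixed multiple of $s$, and with a bounded constant. It divides the band into two bands of lower order, with constant at most $\max(A,C)$. The induction hypothesis applies to both, and the number of intervals $J$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(ii)]
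Put $\delta_*=\varepsilon/(4n_0)$, and apply Proposition \ref{reduction} with $\delta$ sufficiently small in terms of $\varepsilon$. Each arc has total curvature $O(\delta)$. We must bound $\Bg(\Gamma)$ for each arc $\Gamma$. By exponential decay, a sufficiently remote part of an end has $\Bg\leq2$, so it suffices to treat bounded subarcs.

Rotate so that $\Gamma$ has slope $O(\delta)$. Remove from the $x$-axis the projections of the balls and of the endpoints of all arcs. The part of $\Gamma$ over the removed set has bounded length and boundedly many components. The rest of $\Gamma$ lies over boundedly many intervals. Let $I$ be one of them.

Call an arc \emph{flat} if it has slope at most $10$ at some point over $I$. Flat arcs are disjoint graphs over all of $I$, and there are at most $n_0$ of them. Call two consecutive flat arcs \emph{close} at $x$ if their slopes differ by at most $\delta_*$ throughout $I$ and their vertical distance at $x$ is at most $\varrho_I(x)/10$. For a pair satisfying the slope condition, this distance minus $\varrho_I/10$ is monotone on each half of $I$. So $I$ splits into at most $2n_0+1$ intervals $I'$ on which closeness does not change. Over $I'$, let $f_1<\dots<f_n$ be the maximal chain of close arcs containing $\Gamma$. Their slopes are at most $\varepsilon/2$.

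We claim that all other arcs stay at distance at least $c\varrho_I(x)$ from the segment $\{x\}\times[f_1(x),f_n(x)]$. An arc that is not flat is steep and has no endpoint over $I$. If it came closer, it would cross one of the $f_i$. For flat arcs it suffices to consider the two neighbours of the chain. Such a neighbour may be at vertical distance more than $\varrho_I(x)/10$. If it is not, its slope differs from that of the adjacent $f_i$ by at least $\delta_*/2$ throughout $I$. As the two graphs do not meet over $I$, their vertical distance is then at least $\delta_*\varrho_I(x)/2$. This proves the claim.

Take $\gamma_+=f_n+c'\varrho_I$ and $\gamma_-=f_1-c'\varrho_I$, with $c'$ small. Restrict to $I'\cap\{\varrho_I\geq C\}$, which discards only a bounded length. The claim and \eqref{decay} give (B2), with $t=0$ and with $\lambda$ a fixed constant. Since $\gamma_+-\gamma_-\leq C\varrho_I$, they also give the integral bound in (B1). The rest of (B1) follows from \eqref{decay} and Lemma \ref{harnack}, because $q\leq2\delta$ on the arcs. We thus have a band whose constant depends only on $k$ and $W$, and Proposition \ref{band} finishes the proof.
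\end{proof}

\section{The Morse index of the saddle solutions}

Now $W(u)=(1-u^2)^2/4$. For $L>\pi$, let $p_L$ be the odd $2L$-periodic solution of $p''=p^3-p$ that is positive on $(0,L)$. For $L\leq\pi$ put $p_L=0$. Let $n(L)$ be the integrated density of states of $-\Delta+3p_L(y)^2-1$ at zero, that is, the number of nonpositive eigenvalues per unit area. For $L\leq\pi$ we have $n(L)=1/(4\pi)$.

In each nodal sector, $|u_k|$ dominates the nonnegative Dirichlet solution on any ball or rectangle contained in the sector. This is the standard comparison for the concave nonlinearity $u-u^3$. It follows that $1-|u_k|$ decays exponentially with the distance to the nodal lines, uniformly in $k$. So $u_k$ satisfies \eqref{growth}, it has $2k$ ends, and $P$ is a regular polygon of area $2k\sigma_0^2\cot(\pi/2k)$. Theorem \ref{main2}(i) gives the lower bound in Theorem \ref{main3}.

\begin{lem}\label{weyl}
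$\displaystyle\limsup_{k\to\infty}k^{-2}\ind(u_k)\leq\frac2\pi\int_0^\infty Ln(L)\,dL.$
\end{lem}
\begin{proof}
Fix a large $L_0$. Let $\Pi$ be the regular $2k$-gon whose sides are perpendicular to the nodal rays, at distance $kL_0/\pi$ from the origin. We use Neumann bracketing.

{\bf Step 1.} {\em Inside $\Pi$.}
Cut $\Pi$ by a square grid of side $T$. The $O(k)$ incomplete squares are convex, so each contributes at most $C(T)$ eigenvalues. Suppose $\pi|X_k|/k\to L>0$. Near $X_k$ the nodal lines converge to parallel lines at mutual distance $L$. Comparison on long rectangles shows that, in suitable coordinates, any limit of $|u_k(X_k+\cdot)|$ is at least $|p_L(y)|$.

Let $N_T(L)$ be the largest number of nonpositive Neumann eigenvalues of $-\Delta+3p_L^2-1$ on a square of side $T$, over all positions of the square. It is at most $CT^2$. By Fatou's lemma, the contribution of $\Pi$ is at most
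\[k^2\Big(\frac2\pi\int_0^{L_0}L\,\frac{N_T(L)}{T^2}\,dL+o(1)\Big).\]
As $T\to\infty$, $N_T(L)/T^2\to n(L)$, by Dirichlet-Neumann bracketing and separation of variables.

{\bf Step 2.} {\em Outside $\Pi$.}
The exterior consists of $2k$ copies of
\[\{x>kL_0/\pi,\ |y|<\ell(x)\},\qquad\ell(x)=x\tan(\pi/2k),\]
in which we may assume $u_k$ has the sign of $y$. We claim that
\begin{equation}\label{pot}
3u_k^2-1\geq3g(y)^2-1-Ce^{-c\ell}.
\end{equation}
This is clear for $|y|\geq\ell/2$. On the box $\{|x'-x|<\ell/2,\ 0<y<\ell/2\}$, the difference $D=g(y)-u_k$ solves $\Delta D=(g^2+gu_k+u_k^2-1)D$. By comparison on rectangles, the coefficient is at least $3g^2-1-o(1)$ as $L_0\to\infty$. The function $\phi=g+g\sqrt{1-g^2}$ is comparable to $\min(y,1)$ and satisfies
\[-\phi''+(3g^2-1)\phi=2g^3+\tfrac32g\sqrt{1-g^2}\geq c\phi.\]
So, for small $c$, $C\phi(y)e^{-c\ell/2}\cosh(c(x'-x))$ is an upper barrier for $D$. This proves \eqref{pot}.

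The Neumann operator $-\partial_y^2+3g^2-1$ on $(-\ell,\ell)$ has first eigenvalue $O(e^{-c\ell})$, first eigenfunction close to a multiple of $g'$, and a uniform spectral gap. With $\alpha(x)=\int_{-1}^1\psi\,dy$, the quadratic form on our region is therefore at least
\[\int_{kL_0/\pi}^\infty\Big(\frac12\alpha'^2-Ce^{-cx/k}\alpha^2\Big)dx.\]
Calogero's bound for monotone potentials \cite[Section XIII.3]{RS} says that $-\partial_x^2-V$ has at most $\frac2\pi\int\sqrt V$ negative Dirichlet eigenvalues on a half line. So the last form has index at most $1+Cke^{-cL_0}$. Sum over the $2k$ regions and let $k$, $T$ and $L_0$ tend to infinity, in this order.
\end{proof}

For $L>\pi$ write the first integral as $2p_L'^2=(1-p_L^2)^2-\xi^2$, with $0<\xi<1$. Define $\mu\in(0,1)$ by
\[\mu^2=\sqrt{1+3\xi^2}-1,\qquad\text{that is,}\qquad\xi^2=\mu^2(2+\mu^2)/3.\]

\begin{lem}\label{ids}
For $L>\pi$ we have $n(L)\leq\mu/(4L)$.
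\end{lem}
\begin{proof}
Consider the $L$-periodic operator $-\partial_y^2+3p_L^2-1$. Direct substitution shows that $1+\mu^2/3-p_L^2$ is a positive periodic eigenfunction with eigenvalue $-\mu^2$. The function $p_L'$ is antiperiodic, has one zero per period, and has eigenvalue $0$. So $0$ is an endpoint of the first gap. The first Dirichlet eigenvalue on $(0,L)$ lies in the closure of this gap. It is positive, because $p_L$ is a strict supersolution. Hence the first band is $[-\mu^2,0]$.

We use the standard properties of the quasimomentum $\kappa(\lambda)$; see \cite{MO}. It is analytic in the upper half plane and continuous up to $\R$. It satisfies $\operatorname{Im}\kappa\geq0$ and $\kappa\sim\sqrt\lambda$ at infinity. It is purely imaginary on $(-\infty,-\mu^2)$, it has a square root zero at $-\mu^2$, and it increases from $0$ to $\pi/L$ on the first band.

Thus $\kappa(\lambda)/\sqrt{\lambda+\mu^2}$ is bounded and analytic in the upper half plane, and its boundary values have nonnegative imaginary part. It is therefore a Herglotz function. Being real on $(-\mu^2,0)$, it is nondecreasing there. So $\kappa(-t^2)\leq\frac\pi L\sqrt{1-t^2/\mu^2}$ for $|t|\leq\mu$, and
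\[n(L)=\frac1{2\pi}\int_{-\mu}^\mu\frac{\kappa(-t^2)}\pi\,dt\leq\frac\mu{4L}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
In the integral for the half period, substitute $1-(1-p^2)^2=(1-\xi^2)\sin^2\vartheta$. This gives
\[\frac L\pi=\frac1\pi\int_{-\pi/2}^{\pi/2}\frac{d\vartheta}{\big(1-\sqrt{1-\xi^2}\sin\vartheta\big)^{1/2}}=\sum_{j\geq0}c_j(1-\xi^2)^j,\qquad c_j=\frac1{64^j}\binom{4j}{2j}\binom{2j}j.\]
In particular $L$ is decreasing in $\mu$. Here $c_0=1$ and $c_1=3/16$. The inequality $\binom{2j}j\leq4^j/\sqrt{\pi j}$ gives $c_j\leq1/(\sqrt2\pi j)$. Hence
\[\frac L\pi-1\leq-\frac{\log\xi^2}{\sqrt2\pi}-\Big(\frac1{\sqrt2\pi}-\frac3{16}\Big)(1-\xi^2).\]
Since $\xi^2=\mu^2(2+\mu^2)/3$,
\[-\int_0^1\log\xi^2\,d\mu=4-2\sqrt2\arctan\frac1{\sqrt2}=2.2591\ldots,\qquad\int_0^1(1-\xi^2)\,d\mu=\frac{32}{45}.\]
Therefore
\[\frac1\pi\int_\pi^\infty\mu\,dL=\int_0^1\Big(\frac L\pi-1\Big)d\mu\leq0.5085-0.0267<0.482.\]
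Lemmas \ref{weyl} and \ref{ids} now give
\[\limsup_{k\to\infty}\frac{\ind(u_k)}{k^2}\leq\frac14+\frac1{2\pi}\int_\pi^\infty\mu\,dL<0.491.\qedhere\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACM} F. Alessio, A. Calamai and P. Montecchiari, Saddle-type solutions for a class of semilinear elliptic equations, Adv. Differential Equations 12 (2007).

\bibitem{CP} J. Carr and R. Pego, Metastable patterns in solutions of $u_t=\varepsilon^2u_{xx}-f(u)$, Comm. Pure Appl. Math. 42 (1989).

\bibitem{DKP} M. del Pino, M. Kowalczyk and F. Pacard, Moduli space theory for the Allen-Cahn equation in the plane, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{GG} N. Ghoussoub and C. Gui, On a conjecture of De Giorgi and some related problems, Math. Ann. 311 (1998).

\bibitem{GNY} A. Grigor'yan, Y. Netrusov and S.-T. Yau, Eigenvalues of elliptic operators and geometric applications, Surveys in Differential Geometry IX, International Press, 2004.

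\bibitem{Gui} C. Gui, Even symmetry of some entire solutions to the Allen-Cahn equation in two dimensions, arXiv:1102.4022.

\bibitem{HT} J. Hutchinson and Y. Tonegawa, Convergence of phase interfaces in the van der Waals-Cahn-Hilliard theory, Calc. Var. PDE 10 (2000).

\bibitem{KLP} M. Kowalczyk, Y. Liu and F. Pacard, The space of 4-ended solutions to the Allen-Cahn equation in the plane, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).

\bibitem{KLPW} M. Kowalczyk, Y. Liu, F. Pacard and J. Wei, End-to-end construction for the Allen-Cahn equation in the plane, Calc. Var. PDE 52 (2015).

\bibitem{LW} Y. Liu and J. Wei, A complete classification of finite Morse index solutions to elliptic sine-Gordon equation in the plane, arXiv:1806.06921.

\bibitem{LZ} Z. Long and W. Zou, On the Allen-Cahn equation, arXiv:2610.28080.

\bibitem{Man} C. Mantoulidis, A note on the Morse index of $2k$-ended phase transitions in $\R^2$, arXiv:1705.07580.

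\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii, A characterization of the spectrum of the Hill operator, Mat. Sb. 97 (1975).

\bibitem{Modica} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, Comm. Pure Appl. Math. 38 (1985).

\bibitem{RS} M. Reed and B. Simon, Methods of Modern Mathematical Physics IV, Academic Press, 1978.

\bibitem{Smy} P. Smyrnelis, Gradient estimates for semilinear elliptic systems and other related results, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).

\bibitem{Vas} L. N. Vaserstein, On systems of particles with finite-range and/or repulsive interactions, Comm. Math. Phys. 69 (1979).

\bibitem{Wang} K. Wang, Some remarks on the structure of finite Morse index solutions to the Allen-Cahn equation in $\R^2$, arXiv:1506.00499.

\bibitem{WW} K. Wang and J. Wei, Finite Morse index implies finite ends, Comm. Pure Appl. Math. 72 (2019).

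\end{thebibliography}

\end{document}
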